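# The length of mod $p$ Hecke eigenspaces for $\mathrm{GL}_2$ over an unramified field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be the unramified extension of $\mathbb Q_p$ of degree $f$, and let $\pi$ be the mod $p$ representation of $\mathrm{GL}_2(F)$ on a Hecke eigenspace of automorphic forms on a definite quaternion algebra. Suppose that the local Galois representation is reducible, and make the usual genericity and multiplicity one assumptions. We prove that $\pi$ has length exactly $f+1$, and that it is semisimple when the local Galois representation is. This was predicted by Breuil and Paškūnas and was known for $f\le 2$.

The supersingular constituents are separated by expanding ordinary forms on Shimura varieties of increasing dimension along the basic locus. The size of the resulting subrepresentations is computed on the Fargues–Fontaine curve.

## 1. Introduction

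### 1.1. Framework

Let $F/\mathbb Q_p$ be unramified of degree $f$, with ring of integers $\mathfrak O$ and residue field $\mathbb F_q$. Let $k$ be an algebraic closure of $\mathbb F_q$. Put $G=\mathrm{GL}_2(F)$ and $K=\mathrm{GL}_2(\mathfrak O)$. We write $K_1$ for the first congruence subgroup, $I_1$ for the upper pro-$p$ Iwahori subgroup, $Z_1$ for its center, $T$ for the diagonal torus and $B^-$ for the lower Borel subgroup.

The embeddings $a\mapsto a^{p^\tau}$ of $\mathbb F_q$ are indexed by $\tau\in\mathbb Z/f$. A *weight* is an irreducible $k$-representation of $K$, and $(a_0,\dots,a_{f-1})$ denotes the weight $\bigotimes_\tau(\mathrm{Sym}^{a_\tau}k^2)^{(\tau)}$.

The Satake isomorphism ([BL], [Her]; its inverse is constructed in [Oll]) identifies the Hecke algebra of a weight with $k[X_*^+(T)]$. An irreducible admissible representation is *supersingular* if the noninvertible generator of this algebra acts by zero on its weights. Nonzero Satake parameters lead to principal series. The parameter zero says very little, and for $f>1$ it has been difficult even to count the supersingular constituents of the representations that occur in nature.

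We work in the definite case of the global setting of [BHHMS4, §2.6] (see also [BHHMS1, §8.1]). Let $L$ be a totally real field in which $p$ is inert, with $L_p=F$. Let $D$ be a totally definite quaternion algebra over $L$, split at $p$. Let $\mathcal S$ be the space of smooth functions $D^\times\backslash D_f^\times\to k$, and put
$$\pi=\mathrm{Hom}_{U^p}(M,\mathcal S)[\mathfrak m]\neq0 .$$
Here $U^p$ is a tame level, $M$ is a lattice in a type for $U^p$ (possibly trivial), and $\mathfrak m$ is a maximal ideal in an algebra of Hecke operators away from $p$, attached to a Galois representation $\bar r$. The level is small enough for the forms of level $U^pI_1$, type $M$ and given central character to lift to characteristic zero. We make the assumptions of *loc. cit.*:

- $\bar r|_{\mathrm{Gal}_{L(\mu_p)}}$ is irreducible, and the framed deformation rings are formally smooth at the places $w\nmid p$ where $D$ or $\bar r$ ramifies.
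- The local representation $\bar\rho$ at $p$ is reducible. Up to twist, its restriction to inertia is
$$\begin{pmatrix}\omega_f^{\sum(r_\tau+1)p^\tau}&*\\0&1\end{pmatrix},\qquad \max(12,2f+1)\le r_\tau\le p-\max(15,2f+4).$$
- Every weight has multiplicity at most one in the $K$-socle of $\pi$.

In particular $p>4f$. The Serre weights of $\bar\rho^{ss}$ are indexed by the subsets of $\mathbb Z/f$. The cardinality of the subset is called the *level* of the weight.

### 1.2. Results

**1.2.1.** Breuil and Paškūnas [BP, p. 107] predicted that $\pi$ has one irreducible constituent for each level. We prove this.

**Theorem 1.1.** *The representation $\pi$ has length $f+1$.*

i. *If $\bar\rho$ is split, then $\pi=\pi_0\oplus\dots\oplus\pi_f$, where $\pi_\ell$ is irreducible and its $K$-socle is the sum of the Serre weights of level $\ell$.*

ii. *If $\bar\rho$ is not split, then $\pi$ is uniserial with constituents $\pi_0,\dots,\pi_f$.*

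*In both cases $\pi_0$ and $\pi_f$ are principal series and the other $\pi_\ell$ are supersingular.*

For $f=2$ the theorem is due to Hu and Wang [HW] and to Breuil, Herzig, Hu, Morra and Schraen [BHHMS2]. For general $f$, the latter authors proved in [BHHMS4] that $\pi$ has length at most $f+1$, with two principal series constituents and supersingular remaining ones, and that it is uniserial in the nonsplit case. They point out that no example with two or more supersingular constituents was known, and that semisimplicity in the split case was open. Finite length without multiplicity one is treated in [Be].

Our argument applies to definite quaternion algebras; we do not treat the cohomology of Shimura curves. Nor do we discuss whether $\pi$ depends only on $\bar\rho$, for which see [BHHKMSS].

**1.2.2.** What is missing after [BHHMS4] is a supply of proper subrepresentations. We construct them from the nonzero Satake parameter of $\pi_0$.

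For $1\le j<f/2$, this parameter gives an ordinary mod $p$ form on a Shimura variety of dimension $2j$. The expansion of the form along the basic locus generates a subrepresentation of $\pi$, which contains a weight of level $j$ (§5). This subrepresentation is a quotient of the cohomology of the ordinary locus of a Rapoport–Zink space, and that locus is a space of line subbundles of degree $-j$ of the trivial bundle on the Fargues–Fontaine curve (§4).

We measure a representation by its rank over the Iwasawa algebra of an elliptic torus. Galois cohomology shows that each constituent just produced has rank at most $2\binom{2f}{2j}$ (§3). The weights of level $j$ already account for exactly this rank (§2). So they form a constituent by themselves.

**1.2.3.** Several ideas are borrowed. Restricting mod $p$ forms to the supersingular locus goes back to Serre [Se], and reading off weights on Goren–Oort strata to [DKS]. Lemma 5.2 adapts an argument of Diamond and Kassaei [DK], and the contraction in Proposition 5.1 is Hida's. Proposition 4.1 is an instance of the comparison in [GIZ] between analytic families of isocrystals and the charts of [FS]. Lemma 3.1 is close to [CKZ]. The resolution in Proposition 3.3 is modeled on the one used for Drinfeld's compactification in [BG]. Symmetric powers of $\mathrm{Div}^1$ were first applied to $\pi$ in [BHHMS3].

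## 2. Subrepresentations and their ranks

### 2.1. The rank

Let $\Pi=\left(\begin{smallmatrix}0&1\\p&0\end{smallmatrix}\right)$. Then $F'=F[\Pi]$ is a ramified quadratic extension of $F$, and $T'_1=1+\Pi\,\mathfrak O[\Pi]$ lies in $I_1$. The ring $\Lambda'=k[[T_1'/Z_1]]$ is a power series ring in $f$ variables.

If $V$ is a smooth representation of $G$ with a central character, and $V^\vee$ is finitely generated over $\Lambda'$, we write $\operatorname{rk}V$ for the rank of $V^\vee$. It is additive in exact sequences and invariant under twisting. Put
$$b_\ell=2\binom{2f}{2\ell}.$$
Then $b_\ell=b_{f-\ell}$, and $b_\ell$ is strictly increasing for $\ell\le f/2$.

### 2.2. Levels

The representation $\pi$ contains a principal series $\pi_0=\mathrm{Ind}_{B^-}^G(\theta_1\otimes\theta_2)$, whose socle is the weight of level $0$. Twisting by a Hecke character, we may assume that $\theta_2$ is unramified. That weight is then $(r_0,\dots,r_{f-1})$. For $2j\le f$, the weight
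$$\sigma_j=(p-2-r_0,\ r_1+1,\ \dots,\ p-2-r_{2j-2},\ r_{2j-1}+1,\ r_{2j},\dots,r_{f-1})\otimes{\det}^{\sum_{i<j}p^{2i}(r_{2i}+1-p)}$$
is a Serre weight of $\bar\rho^{ss}$ of level $j$ [BP, §11].

If $\bar\rho$ is split, $\pi$ contains a second principal series. Exchanging the two characters of $\bar\rho$ exchanges the two principal series, replaces $r_\tau$ by $p-3-r_\tau$, and replaces the level $\ell$ by $f-\ell$.

For a subrepresentation $V\subseteq\pi$, let $A(V)$ be the set of levels of those Serre weights of $\bar\rho^{ss}$ that are subquotients of $V^{K_1}$.

**Proposition 2.1.**

i. *The map $V\mapsto A(V)$ is injective, $A(V+V')=A(V)\cup A(V')$, and $A(\pi)=\{0,\dots,f\}$. If $\bar\rho$ is split, the $K$-socle of $V$ is the sum of all Serre weights with level in $A(V)$. Otherwise $A(V)$ is an initial segment.*

ii. $\operatorname{rk}V=\sum_{\ell\in A(V)}b_\ell$.

iii. *There is an inclusion-reversing map $V\mapsto V^\perp$ on subrepresentations, with $\operatorname{rk}V^\perp=\operatorname{rk}\pi-\operatorname{rk}V$.*

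*Proof.* Statement i is proved in [BHHMS4, §§3–4]. (The results there hold over every large finite field and pass to $k$.)

The same paper computes $\operatorname{gr}V^\vee$ for the filtration by powers of the maximal ideal of $k[[I_1/Z_1]]$. It is a sum of quotients of $R=k[y_\tau,z_\tau]$ by radical monomial ideals containing all $y_\tau z_\tau$. With suitable normalizations, $\operatorname{gr}\Lambda'$ maps onto $k[y_\tau+z_\tau]\subset R$. Every coordinate $f$-plane on which all $y_\tau z_\tau$ vanish maps isomorphically to $\operatorname{Spec}k[y_\tau+z_\tau]$. Hence $V^\vee$ is finitely generated over $\Lambda'$, and $\operatorname{rk}V$ is the total number of $f$-dimensional components of the summands. We count them.

In the split case the summands are indexed by cyclic words $\lambda=(\lambda_\tau)$ subject to two rules:

- a letter $x$, $x+1$ or $x+2$ is followed by $x$, $x+2$ or $p-2-x$;
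- a letter $p-3-x$, $p-2-x$ or $p-1-x$ is followed by $x+1$, $p-3-x$ or $p-1-x$.

Let $\ell(\lambda)$ be the number of letters equal to $x+1$, $x+2$ or $p-3-x$. The word $\lambda$ occurs in $\operatorname{gr}V^\vee$ exactly when $\ell(\lambda)\in A(V)$. Its summand has two branches at each $\tau$ with $\lambda_\tau\in\{x+1,p-2-x\}$, and one branch at the other $\tau$. Counting components with weight $u^{\ell(\lambda)}$ gives
$$\operatorname{tr}\begin{pmatrix}1+u&2\\2u&1+u\end{pmatrix}^{f}=(1+\sqrt u)^{2f}+(1-\sqrt u)^{2f}=\sum_\ell b_\ell u^\ell .$$

In the nonsplit case [BHHMS4, §4], the letters $x+2$ and $p-3-x$ are forbidden outside a subset $J_{\bar\rho}$ of $\mathbb Z/f$. At those places the letters $x$ and $p-1-x$ acquire a second branch. A component occurs for $V$ exactly when $\ell(\lambda)$, increased by the number of second branches it uses, lies in $A(V)$. Record a second branch by changing $x$ to $x+2$, or $p-1-x$ to $p-3-x$. This is a bijection with the components counted above, and ii follows.

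For iii, $V^\perp$ is the subrepresentation attached to $\pi/V$ by the essential self-duality $\mathrm{Ext}^{2f}(\pi^\vee,k[[I_1/Z_1]])\cong\pi^\vee$. It has the same characteristic cycle as $\pi/V$ [BHHMS4, §1.2], hence the same rank. ∎

## 3. Spaces of sections on the Fargues–Fontaine curve

All v-sheaves in this section are over $\mathbb F_q$. Suppose that a group $A$ acts on $\mathcal Y$ and that $\theta$ is a smooth $k$-valued character of $A$. We write $R\Gamma(\mathcal Y/A,\theta)$ for the v-cohomology of $\mathcal O\otimes_{\mathbb F_q}\theta$. Our characters take values in finite fields, so we compute there and then extend scalars.

### 3.1. Divisors

Let $E$ be $F$ or $F'$, with uniformizer $\varpi=p$ or $\Pi$. Let $\mathcal B_E(n)$ be the sheaf of fiberwise nonzero sections of $\mathcal O(n)$ on the curve attached to $E$, and put $\mathrm{Div}^n_E=\mathcal B_E(n)/E^\times$. We identify characters of $E^\times$ with Galois characters by class field theory, and denote the cyclotomic character by $\omega$.

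**Lemma 3.1.**

i. $R\Gamma(\mathrm{Div}^1_E,\theta)\cong R\Gamma(\mathrm{Gal}_E,\theta)$.

ii. *The Künneth formula holds for finite products of spaces $\mathrm{Div}^n_E$ with $n<p$, and for external products of characters.*

iii. *If $n<p$ and $\theta\ne1,\omega$, then $R\Gamma(\mathrm{Div}^n_E,\theta)=\bigwedge^nH^1(\mathrm{Gal}_E,\theta)[-n]$. This has dimension $\binom{[E:\mathbb Q_p]}{n}$.*

*Proof.* We have $\mathcal B_E(1)=\operatorname{Spd}\mathbb L$, where $\mathbb L=\mathbb F_q((X^{1/p^\infty}))$ is the tilt of the completed Lubin–Tate extension. The units act through the Galois group and $\varpi$ acts as Frobenius [FS, §II.2]. Passing to the completed algebraic closure of $\mathbb L$ and using Artin–Schreier theory gives i.

Consider next a product of $m$ spaces $\mathrm{Div}^1$. The product of the $\operatorname{Spd}\mathbb L$ is a quasi-Stein perfectoid space. Its ring of functions $\mathcal A$ consists of the series $\sum c_aX^a$, $a\in\mathbb Z[1/p]^m$, such that for every $w\in\mathbb R_{>0}^m$ and every $C$, only finitely many terms satisfy $a\cdot w\le C$.

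Let $J_i\subset\mathcal A$ consist of the series all of whose terms have $a_l>0$ for some $l\le i$. These subspaces are stable under the group and are topological direct summands. On $J_i/J_{i-1}$ the uniformizer $\varpi_i$ of the $i$-th factor is topologically nilpotent. So $\theta(\varpi_i)\varpi_i-1$ is a topological automorphism. As $\varpi_i$ is central, the group cohomology of $(J_i/J_{i-1})\otimes\theta$ vanishes.

We may therefore replace $\mathcal A$ by the discrete module $\mathcal A/J_m=(\mathbb L/\mathfrak m_{\mathbb L})^{\otimes m}$, and likewise for each factor. This proves ii when all $n$ are $1$.

The sum map $(\mathrm{Div}^1)^n\to\mathrm{Div}^n$ is proper and quasi-pro-étale, and is the sheaf quotient by $\mathfrak S_n$ [FS, Prop. II.3.6]. Its pullback to a strictly totally disconnected space is affinoid perfectoid. So it has no higher direct images of $\mathcal O$, and the invariants in the direct image are $\mathcal O$. Since $n<p$, cohomology on $\mathrm{Div}^n$ is the invariant part of cohomology on $(\mathrm{Div}^1)^n$. This gives ii in general.

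For $\theta\neq1,\omega$, Galois cohomology is concentrated in degree $1$ and has dimension $[E:\mathbb Q_p]$. The Koszul sign rule then gives iii. ∎

### 3.2. Pairs of sections

For $0\le i\le f$, let $Y_i$ be the sheaf of fiberwise nonzero sections of $\mathcal O(i)^2$ on the curve attached to $F$. It carries an action of $G$. We have $Y_0=F^2\smallsetminus 0$, and for $i\ge1$ the sheaf $Y_i$ is a quasi-compact perfectoid space [FS, Prop. II.2.5].

For $i+m=j$ with $1\le j\le f$, multiplication of sections defines
$$\mu_m:\ \mathcal Y_{i,m}:=\big(Y_i\times\mathcal B_F(1)^m\big)/(F^\times)^m\longrightarrow Y_j .$$
Here $(F^\times)^m$ acts so as to preserve the product, and $\mathcal Y_{i,m}/F^\times=Y_i/F^\times\times(\mathrm{Div}^1_F)^m$. The map $\mu_m$ is proper [FS, §II.3] with finite fibers, hence quasi-pro-étale [Sch, Prop. 13.6].

Let $\chi_0$ be a character of $\mathfrak O^\times$ and let $\lambda\in k^\times$. The kernel $\mathcal F$ of $\mathrm{Fr}_q\otimes\lambda-1$ on $\mathcal O\otimes\chi_0$ is a $k$-local system of rank one. The scalar $p^j$ acts on $\mathcal Y_{i,m}$ as the $q$-Frobenius. Since $j<p$, the Artin–Schreier sequence gives
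$$R\Gamma(\mathcal Y_{i,m}/\mathfrak O^\times,\mathcal F)=\bigoplus_\chi R\Gamma(\mathcal Y_{i,m}/F^\times,\chi).\tag{3.1}$$
The sum is over the $j$ characters $\chi$ of $F^\times$ that extend $\chi_0$ and satisfy $\chi(p)^j=\lambda$. The summands are the eigenspaces of the scalar $p$. The left side is étale cohomology of a spatial diamond, so these are complexes of smooth representations of $G$.

Call $\chi$, or $\chi_0$, *generic* if it differs on $\mathfrak O^\times$ from $\omega^a$ for all $|a|\le2$.

**Proposition 3.2.** *Let $\chi$ be generic. Then $R\Gamma(Y_i/F^\times,\chi)=V_i(\chi)[-2i]$ for a smooth representation $V_i(\chi)$ of rank $b_i$. Moreover $R\Gamma(\mathcal Y_{i,m}/F^\times,\chi)$ is a finite sum of copies of $V_i(\chi)[-2i-m]$.*

*Proof.* Identify $F^2$ with $F'$. Since $p=\Pi^2$, this identifies $Y_i$ with $\mathcal B_{F'}(2i)$. Thus $Y_i/F'^\times=\mathrm{Div}^{2i}_{F'}$, which is a point if $i=0$.

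Let $\theta$ be any character of $F'^\times$ extending $\chi$. By genericity $\theta\ne1,\omega$. By Hochschild–Serre and Lemma 3.1, the cohomology of $F'^\times/F^\times$ with coefficients in the corresponding twist of $R\Gamma(Y_i/F^\times,\chi)$ is concentrated in degree $2i$ and has dimension $\binom{2f}{2i}$.

The simple smooth modules of the compact abelian group $F'^\times/F^\times$ are its characters. So a minimal injective resolution of our complex has a single term, in degree $2i$. Up to twist this term is $C^\infty(F'^\times/F^\times,k)^{\oplus\binom{2f}{2i}}$. As $T_1'/Z_1$ has index two in $F'^\times/F^\times$, its rank is $b_i$.

For the last assertion, consider the $G$-equivariant cup product
$$R\Gamma(Y_i/F^\times,\chi)\otimes R\Gamma(\mathrm{Div}^1_F,\chi)^{\otimes m}\longrightarrow R\Gamma(\mathcal Y_{i,m}/F^\times,\chi).$$
By Lemma 3.1.ii it induces an isomorphism on $F'^\times/F^\times$-cohomology for every $\theta$. Its cone is bounded below, hence acyclic. Now use Lemma 3.1.iii with $n=1$. ∎

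### 3.3. Nowhere vanishing sections

Let $Y_j^\circ\subset Y_j$ be the open locus of pairs of sections without a common zero. It is the complement of the image of $\mu_1$.

**Proposition 3.3.** *Let $1\le j\le f/2$ and let $\chi_0$ be generic. Then*
$$R\Gamma_c(Y_j^\circ/\mathfrak O^\times,\mathcal F)=\bigoplus_\chi E_j(\chi)[-2j],$$
*with $\chi$ as in (3.1). Each $E_j(\chi)$ has a finite filtration with one graded piece $V_j(\chi)$ and all others of the form $V_i(\chi)$, $i<j$.*

*In particular, the irreducible subquotients of $E_j(\chi)$ have rank at most $b_j$. At most one of them, counted with multiplicity, has rank $b_j$.*

*Proof.* Let $\mathcal K^m$ be the part of $\mu_{m*}k$ on which $\mathfrak S_m$ acts by the sign. Absorbing one factor $\mathcal B_F(1)$ into the pair of sections gives maps $\mathcal Y_{i,m+1}\to\mathcal Y_{i+1,m}$. The alternating sums of the pullbacks make $\mathcal K^0\to\dots\to\mathcal K^j$ a complex.

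The stalk of $\mathcal K^m$ at a geometric point consists of the alternating functions on $m$-tuples of common zeros of the two sections. So the stalk of the complex is the augmented cochain complex of the simplex on these zeros. Hence $\mathcal K^\bullet$ resolves the extension by zero of the constant sheaf on $Y_j^\circ$.

The functors $\mu_{m*}$ are exact. By (3.1) and Proposition 3.2, the term $\mathcal K^m$ contributes copies of $V_{j-m}(\chi)$ in total degree $2(j-m)+m+m=2j$. There is exactly one copy for $m=0$. ∎

## 4. Ordinary forms on a Rapoport–Zink space

In §§4 and 5 we fix $1\le j<f/2$, and put $d=2j$ and $\Sigma=\{0,\dots,2j-1\}\subset\mathbb Z/f$.

### 4.1. Automorphic bundles

For $J\subset\mathbb Z/f$, let $H_J$ be the $p$-divisible $\mathfrak O$-module over $\mathbb F_q$ of height $f$, with Lie algebra of type $J$ and $q$-Frobenius $p^{|J|}$. Let $\mathbb X=H_{\{0,2,\dots,2j-2\}}\times H_{\{1,3,\dots,2j-1\}}$. Its group of quasi-isogenies is $G$.

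Let $\mathcal M$ be the special fiber, over $\mathbb F_q$, of the Rapoport–Zink space of $\mathfrak O$-modules $\mathcal G$ of Lie type $\Sigma$ with a quasi-isogeny to $\mathbb X$ [RZ]. It is a formally smooth formal scheme of dimension $d$.

The contravariant Dieudonné crystal of $\mathcal G$ gives rank two bundles $\mathcal H_\tau$ with Hodge subbundles $\omega_\tau$. The latter have rank one for $\tau\in\Sigma$ and are zero otherwise. Kodaira–Spencer gives
$$\Omega^d\cong\bigotimes_{\tau\in\Sigma}\omega_\tau\otimes(\mathcal H_\tau/\omega_\tau)^{-1}.$$

The *essential Verschiebung* $\mathcal H_{\tau+1}\to\mathrm{Fr}^*\mathcal H_\tau$ is the Verschiebung if $\omega_\tau\neq0$, and the inverse of Frobenius otherwise. For $\tau\in\Sigma$, let $\tau^-=\tau-n_\tau$ be the preceding element of $\Sigma$ in the cyclic order. Composing essential Verschiebungs gives the partial Hasse invariant $h_\tau:\omega_\tau\to\omega_{\tau^-}^{p^{n_\tau}}$.

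The *ordinary locus* is where no $h_\tau$ vanishes. There $\mathcal G$ is an extension of a form of $F/\mathfrak O$ by a form of $H_\Sigma$. Trivializing these two groups gives the Igusa tower, a torsor under $T(\mathfrak O)$.

Put
$$\mathcal V=\bigotimes_{\tau\in\Sigma}\omega_\tau^{r_\tau}\otimes\bigotimes_{\tau\notin\Sigma}\mathrm{Sym}^{r_\tau}\mathcal H_\tau,\qquad\mathcal W=\Omega^d\otimes\mathcal V .$$
The $f$-th iterate of the essential Verschiebung defines $v:\mathcal V\to\mathrm{Fr}_q^*\mathcal V$. Since $r_\tau\ge1$, this map vanishes off the ordinary locus. On the ordinary locus it has rank one, and the line bundle $\mathcal V/\ker v$ is built from the Dieudonné module of the connected part of $\mathcal G$. On the Igusa tower this line bundle has a $v$-invariant basis, on which $\mathrm{diag}(t_1,t_2)$ acts by $\theta_1(t_1)^{-1}$.

Let $U$ be the endomorphism of $H^0(\mathcal W)$ given by $v$ followed by the trace of $\mathrm{Fr}_q$ on top forms, that is, by the Cartier operator. We extend it $k$-linearly.

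### 4.2. The ordinary locus

Let $\mathcal M^\circ$ be the ordinary locus in the analytic adic space attached to $\mathcal M$. It has dimension $d-1$. Let $\widetilde{\mathcal M}^\circ$ be its Igusa tower, seen as a v-sheaf.

**Proposition 4.1.** *There is an isomorphism $\widetilde{\mathcal M}^\circ\cong Y_j^\circ\times F^\times$. An element $g\in G$ acts by $(x,\delta)\mapsto(gx,\det(g)\delta)$, and $\mathrm{diag}(t_1,t_2)\in T(\mathfrak O)$ acts by $(x,\delta)\mapsto(t_2x,t_1t_2\delta)$.*

*Proof.* Let $S=\mathrm{Spa}(R,R^+)$ be affinoid perfectoid. Let $\mathcal R\supset\mathcal R^{int}$ be its perfect Robba ring and the integral subring [KL], tensored over $\mathbb Z_p$ with $\mathfrak O$. We use covariant Dieudonné modules, normalized so that $\mathbb Q_p/\mathbb Z_p$ gives the unit object.

The group $H_\Sigma$ gives the $\varphi$-module $(\mathcal R^{int},b^{-1}\varphi)$, where the components of $b$ are $1$ or $p$ and $(b\varphi)^f=p^{d}\varphi^f$. The group $\mathbb X$ gives a $\varphi$-module $\mathcal E$ over $\mathcal R$, corresponding to $\mathcal O(j)^2$. Fix an isomorphism $\bigwedge^2\mathcal E\cong(\mathcal R,b^{-1}\varphi)$.

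By [SW, Thm 25.1.2, Cor. 25.1.3], an $S$-point of $\mathcal M$ is an $\mathcal R^{int}$-lattice $N\subset\mathcal E$ such that $N\subset\varphi(N)$, with quotient locally isomorphic to $b^{-1}\mathcal R^{int}/\mathcal R^{int}$. A point of $\widetilde{\mathcal M}^\circ$ consists in addition of

- a $\varphi$-invariant $x\in N$ spanning a direct summand, and
- an isomorphism of $N/\langle x\rangle$ with the module of $H_\Sigma$.

Indeed, sections of the Tate module extend from $R$ to $R^+$, and trivializations of étale $\varphi$-modules are overconvergent [KL, Thm 8.5.3]. Let $y\in N$ lift the generator of the quotient, and put $\delta=x\wedge y$. Then $(x,\delta)\in Y_j^\circ\times F^\times$, and the equivariance is clear.

Conversely, given $(x,\delta)$, choose $y\in\mathcal E$ with $x\wedge y=\delta$, and write $b\varphi(y)=y+cx$. The lattice spanned by $x$ and $y$ satisfies the condition above if and only if $c\in\mathcal R^{int}$. Replacing $y$ by $y+ax$ changes $c$ by $(b\varphi-1)a$. So we need $b\varphi-1$ to be bijective on $\mathcal R/\mathcal R^{int}$. It suffices to prove this for $1-\Phi$, where $\Phi=p^d\varphi^f$.

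Write $v_r(\sum p^i[a_i])=\inf_i(i+r\,v(a_i))$, so that $v_r(\Phi a)=d+v_{qr}(a)$. If $a-\Phi a\in\mathcal R^{int}$, this identity gives $\liminf_n v_{r/q^n}(a)\ge0$, whence $a\in\mathcal R^{int}$. This proves injectivity.

For surjectivity, write $c=c_1+c_2$, where $c_1\in\mathcal R^{int}[1/p]$ and $c_2$ has coefficients in $R^+$ [KL, §5.2]. A power of $\Phi$ sends $c_1$ into $\mathcal R^{int}$, and the series $\sum_n\Phi^nc_2$ converges. ∎

### 4.3. Eigenforms

The space $H^0(\mathcal M_k,\mathcal W)$ is the inverse limit of the finite dimensional spaces of sections over the proper closed subschemes of $\mathcal M_k$. Fix $\lambda,z\in k^\times$. Let $\mathcal N$ be the closed subspace on which $U$ acts by $\lambda$ and the central element $p\in G$ acts by $z$. Its continuous dual $\mathcal N^\vee$ is a smooth representation of $G$.

**Proposition 4.2.** *The representation $\mathcal N^\vee$ is a quotient of a finite direct sum of representations $E_j(\chi)\otimes(\eta\circ\det)$, with $\chi$ generic.*

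*Proof.* Let $C$ be the direct limit of the groups $H^d_Z(\mathcal M,\mathcal V^\vee)$, over the proper closed subschemes $Z$. By Grothendieck duality on formal schemes [AJL], $C$ is the continuous dual of $H^0(\mathcal M,\mathcal W)$. The transpose of $U$ is induced by the $q$-linear endomorphism $u$ of $\mathcal V^\vee$ dual to $v$.

Extension by zero to the whole analytic locus, followed by the boundary map to local cohomology, gives a map
$$H^{d-1}_c(\mathcal M^\circ,\mathcal V^\vee)\longrightarrow C$$
that commutes with $G$ and $u$.

This map is surjective. Indeed, let $x$ be a closed point of $\mathcal M$. Choose a prime $y$ of $\widehat{\mathcal O}_x$ of dimension one containing no $h_\tau$; it defines a closed point of $\mathcal M^\circ$. The ring $\widehat{\mathcal O}_x$ injects into its completion at $y$, so by local duality $H^{d-1}_y\to H^d_x$ is surjective. A section of $\mathcal W$ orthogonal to the image of our map therefore vanishes in every $\widehat{\mathcal O}_x$, and is zero.

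On the étale site of $\mathcal M^\circ$, the endomorphism $u-\lambda$ of $\mathcal V^\vee\otimes_{\mathbb F_q}k$ is surjective. Its kernel is a local system $\mathcal F'$ of rank one. Since $\mathcal M^\circ$ has dimension $d-1$, we have $H^d_c(\mathcal M^\circ,\mathcal V^\vee)=0$. So the cokernel of $u-\lambda$ on $H^{d-1}_c(\mathcal M^\circ,\mathcal V^\vee)\otimes k$ is $H^d_c(\mathcal M^\circ,\mathcal F')$. Thus $\mathcal N^\vee$ is a quotient of this étale cohomology group on which $p$ acts by a scalar.

By §4.1, up to an unramified twist, $\mathcal F'$ is attached to the Igusa tower by the character $\theta_1(t_1)^{\pm1}$. Proposition 4.1 gives $\mathcal M^\circ=Y_j^\circ/\mathfrak O^\times\times\mathbb Z$, with $G$ acting on $\mathbb Z$ through the valuation of the determinant. On each copy of $Y_j^\circ/\mathfrak O^\times$, the sheaf $\mathcal F'$ is a sheaf $\mathcal F$ as in §3.2, with $\chi_0=\theta_1^{\pm1}|_{\mathfrak O^\times}$. This character is generic by the bounds on the $r_\tau$.

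Proposition 3.3 now shows that $H^d_c(\mathcal M^\circ,\mathcal F')$ is the sum over $\chi$ of the representations $E_j(\chi)\otimes k[\mathbb Z]$, twisted by a character of the determinant. The element $p$ translates $\mathbb Z$ by two. Imposing its eigenvalue leaves two twists of each $E_j(\chi)$. ∎

### 4.4. A product of projective lines

For $0\le i<j$, put
$$N_i=(p-2-r_{2i})+p\,(r_{2i+1}+1).$$

**Lemma 4.3.** *The locus $h_1=h_3=\dots=h_{2j-1}=0$ in $\mathcal M_k$ is the disjoint union of the translates $gP$, $g\in G/K$, of a $K$-stable subvariety $P\cong(\mathbb P^1)^j$. The group $K_1$ acts trivially on $H^0(P,\mathcal W)$, and the dual of this space has irreducible cosocle $\sigma_j$.*

*Proof.* Let $\bigoplus\mathbb D_\tau$ be the contravariant Dieudonné module at a point. We have $V\mathbb D_{\tau+1}=p\mathbb D_\tau$ for $\tau\notin\Sigma$. The equation $h_{2i+1}=0$ says that $V^2\mathbb D_{2i+2}=p\mathbb D_{2i}$.

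On our locus, therefore, $V^f\mathbb D_0=p^{f-j}\mathbb D_0$. So $\mathbb D_0$ comes from an $\mathfrak O$-lattice in the dual of $F^2$. This lattice determines all the $\mathbb D_\tau$ except $\mathbb D_1,\mathbb D_3,\dots,\mathbb D_{2j-1}$, which correspond to arbitrary lines $\omega_{2i}\subset\mathcal H_{2i}$. By Kodaira–Spencer these lines are coordinates. The standard lattice gives $P$.

On $P$, the bundles $\mathcal H_{2i}$ ($i<j$) and $\mathcal H_\tau$ ($\tau\notin\Sigma$) are constant. Their fibers are the corresponding Frobenius twists of the dual of the standard representation of $K$. Put $\mathcal Q_i=\mathcal H_{2i}/\omega_{2i}$, of degree one on the $i$-th factor. Then $\omega_{2i+1}\cong\mathcal Q_i^p$ and $\mathcal H_{2i+1}/\omega_{2i+1}\cong\omega_{2i}^p$. Hence the embeddings $2i$ and $2i+1$ contribute to $\mathcal W$ the line bundle
$$\omega_{2i}^{r_{2i}}\otimes\mathcal Q_i^{\,pr_{2i+1}}\otimes(\omega_{2i}\otimes\mathcal Q_i^{-1})^{1-p}=\mathcal Q_i^{N_i}\otimes(\det\mathcal H_{2i})^{r_{2i}+1-p}.$$
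It follows that
$$H^0(P,\mathcal W)=\bigotimes_{i<j}\Big(\mathrm{Sym}^{N_i}\mathcal H_{2i}\otimes(\det\mathcal H_{2i})^{r_{2i}+1-p}\Big)\otimes\bigotimes_{\tau\notin\Sigma}\mathrm{Sym}^{r_\tau}\mathcal H_\tau .$$

Since $N_i<p^2$, multiplication of polynomials embeds this space, up to a twist, in $\mathrm{Sym}^N\mathcal H_0$, where $N=\sum_i p^{2i}N_i+\sum_{\tau\notin\Sigma}p^\tau r_\tau<q$. In degree less than $q$, the polynomials fixed by a unipotent subgroup of order $q$ of $\mathrm{GL}_2(\mathbb F_q)$ form a line. So the socle is irreducible and generated by the highest weight vector. The base $p$ digits of $N$ and the determinant twist identify it with $\sigma_j^\vee$. ∎

## 5. Ordinary forms on unitary Shimura varieties

### 5.1. The varieties

Choose a quadratic CM extension $L'/L$ that splits $D$ and in which $p=\mathfrak q\bar{\mathfrak q}$ splits. Identify the real places of $L$ with $\mathbb Z/f$ by an isomorphism $\mathbb C\cong\overline{\mathbb Q}_p$.

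For a proper subset $\Sigma'\subset\mathbb Z/f$ of even cardinality, let $D_{\Sigma'}$ be the quaternion algebra that agrees with $D$ at the finite places and is split exactly at the real places in $\Sigma'$. The group $\mathbf G_{\Sigma'}=(D_{\Sigma'}^\times\times L'^\times)/L^\times$ is a unitary similitude group in two variables. Its group of $\mathbb Q_p$-points is $G\times F^\times$, where the second factor is the similitude and is the image of $L_{\bar{\mathfrak q}}'^\times$.

Let $s\in\{0,1,2\}^{\mathbb Z/f}$ be a signature whose set $\Sigma(s)=\{\tau:s_\tau=1\}$ is of this kind. Let $X_s$ be the special fiber over $k$ of the Shimura variety for $\mathbf G_{\Sigma(s)}$, with hyperspecial level at $p$ and sufficiently small level away from $p$ ([TX], [DKS, §2]). It is smooth and projective. It parametrizes abelian varieties $\mathcal A$ with $\mathcal A[\mathfrak q^\infty]$ of Lie type $s$, with polarizations taken up to totally positive units.

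The bundles $\mathcal H_\tau$ and $\omega_\tau$ and the Hasse invariants are defined as in §4.1, and each $\det\mathcal H_\tau$ is torsion. We use the following theorem of Helm and Tian–Xiao ([Hel], [TX, §5]).

**Fact.** *For $\tau\in\Sigma(s)$, the zero locus $Z_\tau$ of $h_\tau$ is a smooth divisor meeting every connected component. It is a $\mathbb P^1$-bundle over some $X_{s'}$, with $\Sigma(s')=\Sigma(s)\smallsetminus\{\tau^-,\tau\}$. The bundle $\mathcal H_{\tau^-}$, and the pairs $(\mathcal H_\nu,\omega_\nu)$ for $\nu\notin[\tau^-,\tau]$, come from $X_{s'}$. The fibers parametrize the lines $\omega_{\tau^-}\subset\mathcal H_{\tau^-}$, and $\omega_\tau\cong(\mathcal H_{\tau^-}/\omega_{\tau^-})^{p^{n_\tau}}$.*

We write $X$ for the variety whose signature is the characteristic function of $\Sigma$. The bundles $\mathcal V$, $\mathcal W$ and the operator $U$ are defined on $X$. Spaces of sections are taken in the limit over all levels away from $p$.

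### 5.2. An ordinary eigenform

**Proposition 5.1.** *There is a nonzero $\xi\in\mathrm{Hom}_{U^p}(M,H^0(X,\mathcal W))[\mathfrak m]$ such that*

- *$\xi$ is an eigenvector of $U$, with nonzero eigenvalue;*
- *the center acts on $\xi$ by a Hecke character $\psi$ of $L'$ that is trivial on the similitude factor at $p$.*

*Proof.* Put $t=\mathrm{diag}(p,1)$, and let $U_t$ be the Hecke operator $[I_1tI_1]$. The $I_1$-fixed function in $\pi_0$ supported on $B^-I_1$ is an eigenvector of $T(\mathfrak O)$ with character $\theta_1\otimes\theta_2$, and of $U_t$ with eigenvalue $\theta_1(p)\neq0$.

By the Deligne–Serre lemma, these eigenvalues and $\mathfrak m$ lift to an automorphic representation of $D^\times$, trivial at infinity and containing the type $M$. It is infinite dimensional, because its $U_t$-eigenvalue is a unit. Extend its central character to a finite order Hecke character $\psi$ of $L'$ with $\psi_{\bar{\mathfrak q}}=1$. To do so, take any finite order extension and multiply it by a character $\eta^c/\eta$, with $\eta$ prescribed at $\mathfrak q$ and $\bar{\mathfrak q}$ [CHT, Lemma 4.1.1].

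The Jacquet–Langlands correspondence now gives a holomorphic $d$-form with the same eigenvalues and central character $\psi$, on the Shimura variety for $\mathbf G_\Sigma$ of level $I_1$ at $p$.

Let $\mathrm{Ig}$ be the $T(\mathbb F_q)$-torsor of the Igusa tower over the ordinary locus of $X$. It has a smooth formal lift, whose generic fiber is a quasi-compact open subspace of the Shimura variety of level $I_1$ meeting every component. Restrict our form to this subspace, scale it to be primitive, and reduce it. We obtain a nonzero eigenvector $\xi_0\in\mathrm{Hom}_{U^p}(M,H^0(\mathrm{Ig},\Omega^d))$.

On the formal Igusa variety, $U_t$ is the trace on $d$-forms along the map that divides $\mathcal A[\mathfrak q^\infty]$ by the $p$-torsion of its connected part. The $q$-Frobenius of $H_\Sigma$ is $p^d$. So the $d$-th iterate of this map reduces to $\mathrm{Fr}_q$, up to the action of the similitude factor. Hence $\xi_0$ is an eigenvector of the Cartier operator, with an eigenvalue $\lambda_0\neq0$.

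By §4.1, $\xi_0$ descends to a $U$-eigensection of $\Omega^d\otimes(\mathcal V/\ker v)$ on the ordinary locus. The operator $U$ kills $\Omega^d\otimes\ker v$. Applying $\lambda_0^{-1}U$ to local lifts therefore gives the unique eigensection $\xi$ of $\mathcal W$ lifting $\xi_0$.

Suppose that the largest order of a pole of $\xi$ along the divisors $Z_\tau$ is $n\ge1$. Since $v$ vanishes on these divisors, the poles of $U\xi$ have order at most $\lceil(n-1)/q\rceil<n$. This is a contradiction, so $\xi$ is regular on $X$. ∎

### 5.3. Restriction to strata

**Lemma 5.2.** *Let $\mathcal W'$ be the tensor product, on $X_s$, of a torsion line bundle with*
$$\bigotimes_{\nu\in\Sigma(s)}\omega_\nu^{k_\nu}\otimes\bigotimes_{\nu\notin\Sigma(s)}\mathrm{Sym}^{k_\nu}\mathcal H_\nu .$$
*Let $\tau\in\Sigma(s)$, and suppose that $\sum_{a=0}^{f-1}k_{\tau+a}p^a<q-1$. Then no nonzero section of $\mathcal W'$ vanishes on $Z_\tau$.*

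*Proof.* We ignore torsion line bundles. For $\kappa\in\mathbb Z^{\Sigma(s)}$, put $\omega^\kappa=\bigotimes\omega_\nu^{\kappa_\nu}$ and $e(\kappa)=\sum\kappa_{\tau+a}p^a$. The sum is over the $0\le a<f$ with $\tau+a\in\Sigma(s)$. The function $e$ takes the value $q-1$ on the weight of $h_\tau$, and vanishes on the weights of the other Hasse invariants.

Let $\nu\notin\Sigma(s)$, and let $\nu-n$ be the preceding element of $\Sigma(s)$. Frobenius and Verschiebung give $\mathcal H_\nu$ a filtration with graded pieces $\omega_{\nu-n}^{\pm p^n}$. So $\mathcal W'$ is filtered by line bundles $\omega^\kappa$ with $e(\kappa)<q-1$.

A nonzero section divisible by $h_\tau$ thus yields a nonzero section of some $\omega^\kappa$ with $e(\kappa)<0$. On a connected component where it is nonzero, divide this section by Hasse invariants for as long as possible. We still have $e(\kappa)<0$, and the section now vanishes identically on no $Z_\nu$.

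Hence $\omega^\kappa$ has nonnegative degree on a fiber of each $Z_\nu$. By the Fact, this says that $p^{n_\nu}\kappa_\nu\ge\kappa_{\nu^-}$ for all $\nu$. Going around the cycle gives $q\kappa_\nu\ge\kappa_\nu$. So all $\kappa_\nu\ge0$, contradicting $e(\kappa)<0$. ∎

**Corollary 5.3.** *A nonzero section of $\mathcal W$ on $X$ has nonzero restriction to $Z_1\cap Z_3\cap\dots\cap Z_{2j-1}$.*

*Proof.* The bundle $\mathcal W$ is as in the lemma, with $k_\nu=r_\nu+2$ for $\nu\in\Sigma$ and $k_\nu=r_\nu$ otherwise. So the restriction to $Z_1$ is nonzero.

By the Fact, this restriction is a section on $X_{s'}$ of a bundle of the same shape, with $(k_0,k_1)$ replaced by $(N_0,0)$. Continue with $\tau=3,5,\dots,2j-1$. At each step, all base $p$ digits of the sum in the lemma are at most $p-2$, so the lemma applies. ∎

### 5.4. The subrepresentation attached to $\xi$

**Theorem 5.4.** *For $1\le j<f/2$ there is a subrepresentation $\pi(j)\subseteq\pi$ with the following properties.*

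- *The level $j$ belongs to $A(\pi(j))$.*
- *Every constituent of $\pi(j)$ has rank at most $b_j$.*
- *At most one constituent, counted with multiplicity, has rank $b_j$.*

*If $\bar\rho$ is split, there is also a subrepresentation $\pi(f-j)$ with these properties, the level $j$ being replaced by $f-j$.*

*Proof.* Write $\mathbf G_\emptyset(\mathbb A_f)=G\times\mathbb G$, where $\mathbb G=F^\times\times\mathbf G_\emptyset(\mathbb A_f^p)$. The Rapoport–Zink uniformization [RZ, Thm 6.30], divided by the totally positive units, gives formally étale maps
$$\Theta_g:\mathcal M_k\to X\qquad(g\in\mathbb G).$$
They cover the basic locus and are compatible with Hecke translations. They satisfy $\Theta_{\gamma g}\circ\gamma=\Theta_g$ for $\gamma\in\mathbf G_\emptyset(\mathbb Q)$. The uniformizing group is $\mathbf G_\emptyset$ because it is the inner form of $\mathbf G_\Sigma$ that is definite at infinity, unchanged away from $p$, and equal to $G\times F^\times$ at $p$.

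Let $\xi$ be as in Proposition 5.1. Since $\xi$ has a central character, $p\in G$ acts on all the forms $\Theta_g^*\xi$ by one scalar $z$.

The $q$-Frobenius of $\mathbb X$ is $p^j$. So the $q$-Frobenius of $X$ corresponds under the $\Theta_g$ to that of $\mathcal M$, composed with $p^{-j}\in G$ and an element of the similitude factor. Hence all the $\Theta_g^*\xi$ are eigenvectors of $U$, with one eigenvalue $\lambda\ne0$. They lie in the corresponding space $\mathcal N$ of §4.3.

For $c\in\mathcal N^\vee$, put
$$\Psi(c)(g_p,g)=\langle g_pc,\ \Theta_g^*\xi\rangle .$$
This is a smooth function on $\mathbf G_\emptyset(\mathbb Q)\backslash\mathbf G_\emptyset(\mathbb A_f)$, with values in the dual of $M$. It has central character $\psi$ and is invariant under the similitude factor at $p$. Such a function is determined by its restriction to $D_f^\times$. The construction commutes with the Hecke operators away from $p$, so we obtain a $G$-equivariant map $\Psi:\mathcal N^\vee\to\pi$.

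By the computation in Lemma 4.3, the stratum $Z_1\cap Z_3\cap\dots\cap Z_{2j-1}$ lies in the basic locus and is covered by the $\Theta_g(g_pP)$. By Corollary 5.3, the composite
$$H^0(P,\mathcal W)^\vee\longrightarrow\mathcal N^\vee\overset{\Psi}\longrightarrow\pi$$
is nonzero. By Lemma 4.3, its image lies in $\pi^{K_1}$ and has cosocle $\sigma_j$. Hence $j\in A(\operatorname{im}\Psi)$.

By Proposition 4.2, $\operatorname{im}\Psi$ is a finite sum of quotients of twists of representations $E_j(\chi)$. By Proposition 2.1.i, the level $j$ occurs in one of these quotients. Call it $\pi(j)$. The assertions on ranks follow from Proposition 3.3.

In the split case, apply the same construction to the second principal series. ∎

## 6. Proof of Theorem 1.1

By Proposition 2.1, each step $V\subset V'$ of a composition series in $\pi$ adds a nonempty set of levels, and $\operatorname{rk}(V'/V)$ is the sum of the corresponding $b_\ell$. By Theorem 5.4, in a composition series of $\pi(j)$, *the step that adds the level $j$ adds no other level*.

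We let $\pi(0)$, and in the split case $\pi(f)$, be the principal series contained in $\pi$. They have rank $2=b_0$, so the statements of Theorem 5.4 hold for them too.

### 6.1. The nonsplit case

The sets $A(V)$ are initial segments. By the observation above, $\{0,\dots,j\}$ occurs among them for every $j<f/2$.

If $A(V)=\{0,\dots,j\}$, then
$$\operatorname{rk}V^\perp=\sum_{\ell>j}b_\ell=\sum_{\ell\le f-1-j}b_\ell ,$$
so $A(V^\perp)=\{0,\dots,f-1-j\}$. Thus every initial segment occurs, and $\pi$ is uniserial of length $f+1$.

### 6.2. The split case

For $j<f/2$, put
$$\pi^{\le j}=\sum_{i\le j}\big(\pi(i)+\pi(f-i)\big),\qquad \pi^{\le-1}=0 .$$
The constituents of $\pi^{\le j}$ have rank at most $b_j$. So $A(\pi^{\le j})$ is exactly the set of $\ell$ with $b_\ell\le b_j$. It follows that every constituent of $\pi/\pi^{\le j}$ has rank greater than $b_j$.

The map $V\mapsto V^\perp$ sends a composition series of $\pi$ to a chain of the same length, whose successive ranks are the same in reverse order. This chain is therefore a composition series. Taking a series through $\pi^{\le j}$, we see that all constituents of $(\pi^{\le j})^\perp$ have rank greater than $b_j$.

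Hence $\pi^{\le j}\cap(\pi^{\le j})^\perp=0$. The sum of these two subrepresentations has the same rank as $\pi$, so it is $\pi$. Thus every $\pi^{\le j}$ is a direct summand of $\pi$.

Write $\pi^{\le j}=\pi^{\le j-1}\oplus\pi^{[j]}$. The levels of $\pi^{[j]}$ are $j$ and $f-j$, so its constituents have rank at least $b_j$. Let $\pi_j$ be the projection of $\pi(j)$ to $\pi^{[j]}$. It contains the level $j$, and by Theorem 5.4 it has a single constituent, of rank $b_j$. So $\pi_j$ is irreducible and $A(\pi_j)=\{j\}$.

In the same way, $\pi(f-j)$ projects onto an irreducible $\pi_{f-j}$ with $A(\pi_{f-j})=\{f-j\}$. Therefore $\pi^{[j]}=\pi_j\oplus\pi_{f-j}$.

For the largest $j<f/2$, the complement of $\pi^{\le j}$ is zero if $f$ is odd. If $f$ is even it has the single level $f/2$, and so is irreducible. This proves that $\pi=\bigoplus_{\ell=0}^f\pi_\ell$, and the socles are given by Proposition 2.1.i.

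In both cases, the constituents other than the two principal series are supersingular by [BHHMS4, §1.1]. ∎

**Remark 6.1.** The proof also shows that $\operatorname{rk}\pi_\ell=2\binom{2f}{2\ell}$. For $1\le j<f/2$, it identifies $\pi_j$, up to twist, with the unique irreducible subquotient of positive rank of one of the representations $V_j(\chi)$ of §3.2.
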